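\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\la}{\mathsf{a}}
\newcommand{\lb}{\mathsf{b}}
\newcommand{\lc}{\mathsf{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[On the Decay of Non-MRA Wavelets]{On the Decay of Wavelets without a Multiresolution Analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an orthonormal wavelet with $\int|\psi|e^{\omega}<\infty$ can fail to come from a multiresolution analysis exactly when $\int\omega(x)(1+x^2)^{-1}dx<\infty$. The same condition governs wavelets for the Hardy space. In particular, wavelets of both kinds can have a $C^\infty$ Fourier transform, which answers a question of Daubechies. The wavelets are built by iterating operator interpolation, and extra translation invariance rules out a multiresolution analysis. In contrast, the condition $\int|x||\psi|^2<\infty$ alone forces one.
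\end{abstract}
\maketitle

\section{Introduction}

Let $Df(x)=\sqrt2f(2x)$ and $Tf(x)=f(x-1)$. We call $\psi$ a \emph{wavelet} if the functions $D^jT^l\psi$, $j,l\in\Z$, form an orthonormal basis of $L^2(\R)$. Wavelets for the Hardy space $H^2=\{f\in L^2(\R):\hat f=0\text{ on }(-\infty,0)\}$ are defined in the same way. Write $W_j$ for the closed span of $\{D^jT^l\psi:l\in\Z\}$, and $V_0=\bigoplus_{j<0}W_j$ for the core space. If the integer translates of one function form an orthonormal basis of $V_0$, then $\psi$ is an \emph{MRA wavelet}.

Journ\'e's wavelet is not an MRA wavelet, but it is not even integrable. Daubechies \cite[Section 5.1]{D} asked whether such examples persist when $\hat\psi$ is required to be smooth, that is, when $\psi$ is required to decay. Lemari\'e-Rieusset \cite{L1,L2} and Auscher \cite{A} showed that they do not if $\psi$ has compact support, or if $\psi$ has some regularity in addition to its decay. For instance, if $|\hat\psi|$ is continuous \emph{and} $\hat\psi(\xi)=O(|\xi|^{-1/2-\epsilon})$, then $\psi$ is an MRA wavelet, and no wavelet for $H^2$ has these two properties; see \cite[Chapter 7]{HW} and \cite{BR}.

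In the other direction, Baggett, Courter and Merrill \cite{BCM} found non-MRA wavelets whose Fourier transforms are smooth on a large bounded interval. Baggett, Jorgensen, Merrill and Packer \cite{BJMP} obtained smoothness on the whole line by giving up orthogonality. As far as we know, no non-MRA orthonormal wavelet with a continuous Fourier transform has been found.

This paper decides what decay alone can do. A \emph{weight} will be a continuous, even, subadditive function $\omega$ which vanishes at $0$ and is nondecreasing on $[0,\infty)$. Let $L^1_\omega=\{f:\int|f|e^\omega<\infty\}$. We prove in Theorem~\ref{T:main} that $L^1_\omega$ contains a non-MRA wavelet if and only if
\begin{equation}\label{E:nqa}
\int_\R\frac{\omega(x)}{1+x^2}\,dx<\infty,
\end{equation}
and that the same is true of wavelets for $H^2$. So the examples do persist, even with $\hat\psi\in C^\infty(\R)$. If decay is measured in $L^2$ the answer is the opposite: by Theorem~\ref{T:moment}, a wavelet with $\int|x||\psi|^2<\infty$ is an MRA wavelet, however rough it may be.

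Our starting point is the paper of Weber \cite{W}. Let $\cL_n$ consist of the wavelets whose core space is invariant under translation by $2^{-n}$, and let $\cM_n=\cL_n\setminus\cL_{n+1}$. Weber showed that these classes can be read off from the support of $\hat\psi$.

\begin{theorem}[\cite{W}]\label{T:weber}
A wavelet $\psi$ lies in $\cL_n$ if and only if, for almost every $\xi$, the integers $l$ with $\hat\psi(\xi+l)\ne0$ are all congruent modulo $2^n$.
\end{theorem}

He then produced members of $\cM_n$, for small $n$, by the operator interpolation of Dai and Larson \cite{DL}, which mixes frequencies by $2\times2$ unitary matrices. Extra invariance is kept as long as the frequencies being mixed differ by multiples of $2^n$. This is useful to us because of the following lemma, which is elementary and probably known.

\begin{lemma}\label{L:nonMRA}
An integrable wavelet in $\cL_1$ is not an MRA wavelet.
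\end{lemma}
\begin{proof}
Suppose that $\varphi$ is a scaling function, with $\hat\varphi(2\xi)=m_0(\xi)\hat\varphi(\xi)$. Since $\varphi(\cdot-\frac12)\in V_0$, we have $e^{-\pi i\xi}\hat\varphi=g\hat\varphi$ with $g$ of period $1$. Hence, almost everywhere, $\hat\varphi$ cannot be nonzero at two points which differ by an odd integer. It follows that $|m_0(\xi)|^2=\sum_l|\hat\varphi(2\xi+2l)|^2$ takes only the values $0$ and $1$. As $|\hat\varphi(2^{-j}\xi)|\to1$ almost everywhere, the same holds for $|\hat\varphi|$, and then for $|\hat\psi(\xi)|^2=|\hat\varphi(\xi/2)|^2-|\hat\varphi(\xi)|^2$. This is impossible for a continuous function of norm one.
\end{proof}

We shall therefore start from a wavelet set and mix frequencies at every scale, always modulo $2^n$, until the discontinuities have been carried off to infinity. For a single shift-invariant space, integrable generators with extra invariance were built by Aldroubi, Sun and Wang \cite{ASW}, also by sending mass to high frequencies. The difficulty here is that all scales must remain orthogonal. Our infinite product is a variant of those in \cite{BCM}, and the random walk which describes it goes back to \cite{CR,DGH}.

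We write $e(x)=e^{2\pi ix}$ and $\hat f(\xi)=\int f(x)e(-x\xi)\,dx$. The inverse transform of $F$ is $F^\vee$. Tilings are understood modulo null sets.

\section{Two Conditions which Force an MRA}

Let $P(\xi)$ be the projection of $\ell^2(\Z)$ onto the fiber of $V_0$, for the fiber map $f\mapsto(\hat f(\xi+l))_{l\in\Z}$. Its rank is the dimension function
\[
d(\xi)=\sum_{j\ge1}\sum_{l\in\Z}|\hat\psi(2^j(\xi+l))|^2 .
\]
This function is integer valued and has integral $1$ over $[0,1]$. By a theorem of Gripenberg and Wang, $\psi$ is an MRA wavelet exactly when $d=1$ almost everywhere \cite[Section 7.3]{HW}.

\begin{theorem}\label{T:qa}
If \eqref{E:nqa} fails, then every wavelet in $L^1_\omega$ is an MRA wavelet in $\cM_0$, and $L^1_\omega$ contains no wavelet for $H^2$.
\end{theorem}
\begin{proof}
We use a theorem of Beurling \cite[Section VII.B]{K}: if $f\in L^1(\R)$ is nonzero and
\[
\int_0^\infty\log\Big(\int_x^\infty|f|\Big)\frac{dx}{1+x^2}=-\infty,
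\]
then $\hat f\ne0$ almost everywhere. It applies to every nonzero $\psi\in L^1_\omega$, since $\int_x^\infty|\psi|\le Ce^{-\omega(x)}$. Thus $\psi\notin H^2$. If $\psi$ is a wavelet, then $d\ge1$, so $d=1$ almost everywhere, and $\psi\notin\cL_1$ by Theorem~\ref{T:weber}.
\end{proof}

The next condition appears in the Balian--Low theorem of Hardin, Northington and Powell \cite{HNP} for finitely generated shift-invariant spaces. As in \cite{W}, we study $V_0$ through its orthogonal complement.

\begin{theorem}\label{T:moment}
A wavelet with $\int|x||\psi(x)|^2dx<\infty$ is an MRA wavelet.
\end{theorem}
\begin{proof}
The integer translates of the functions $D^jT^r\psi$, with $j\ge0$ and $0\le r<2^j$, form an orthonormal basis of $V_0^\perp$. Hence, for almost every $\xi$, the vectors
\[
v_{j,r}(\xi)=\big(2^{-j/2}e(-2^{-j}rl)\,\hat\psi(2^{-j}(\xi+l))\big)_{l\in\Z}
\]
form an orthonormal basis of $\ker P(\xi)$. Therefore
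\begin{align*}
d(\xi)-d(\xi+h)&\le\tr\big(P(\xi)(I-P(\xi+h))\big)=\sum_{j,r}\|P(\xi)v_{j,r}(\xi+h)\|^2\\
&\le\sum_{j,r}\|v_{j,r}(\xi+h)-v_{j,r}(\xi)\|^2 ,
\end{align*}
and the same bound holds for $d(\xi+h)-d(\xi)$. Integration gives
\begin{align*}
\int_0^1|d(\xi+h)-d(\xi)|\,d\xi&\le\int|\psi(x)|^2\sum_{j\ge0}2^{j+2}\sin^2(\pi2^{-j}hx)\,dx\\
&\le C\int|\psi(x)|^2\min(|hx|,|hx|^2)\,dx .
\end{align*}
By dominated convergence this is $o(|h|)$. Thus the Fourier coefficients of $d$ satisfy $(e(nh)-1)\hat d(n)=o(|h|)$, so $d$ is constant.
\end{proof}

\section{Iterated Interpolation}

Let $\X$ be $\R$ or $(0,\infty)$. Let $E\subset\X\setminus\{0\}$ be a finite union of compact intervals whose integer translates tile $\R$ and whose dyadic dilates tile $\X$. Assume that $[k,k+\delta]\subset E$ and $E\cap(0,\delta)=\emptyset$ for some integer $k\ge1$ and some $0<\delta\le1$. If $\X=\R$, assume also that $E=-E$; we then write all formulas for $\xi>0$ and extend them by symmetry.

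Two cases will be needed. One is $\X=(0,\infty)$, $E=[1,2]$, $k=\delta=1$. The other is $\X=\R$ with
\begin{equation}\label{E:journe}
E=\pm\big([\delta,\tfrac12]\cup[k,k+\delta]\big),\qquad k=2^n,\quad\delta=\frac{k}{4k-1}.
\end{equation}
The latter set tiles by dilation because $(2k)^{-1}[k,k+\delta]=[\frac12,2\delta]$.

Put $S=\bigcup_{j\ge1}2^{-j}E$. Then $(0,\delta)\subset S$, and $2S$ is the disjoint union of $S$ and $E$. Let $\theta$ be a real measurable function with compact support in $(0,\delta)$. Define a unitary operator $U$ on $L^2(\X)$ by
\[
\begin{pmatrix}UF(\xi)\\UF(\xi+k)\end{pmatrix}
=\begin{pmatrix}\cos\theta(\xi)&-\sin\theta(\xi)\\ \sin\theta(\xi)&\cos\theta(\xi)\end{pmatrix}
\begin{pmatrix}F(\xi)\\F(\xi+k)\end{pmatrix},\qquad0<\xi<\delta,
\]
and $UF=F$ elsewhere. Let $U_jF(\xi)=U[F(2^j\cdot)](2^{-j}\xi)$. This operator preserves $L^2(2^{j+1}S)$, and for $F\in L^2(2^jS)$ it is given by
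\begin{equation}\label{E:step}
U_jF(\xi)=\cos\theta(2^{-j}\xi)F(\xi)+\sin\theta(2^{-j}\xi-k)F(\xi-2^jk).
\end{equation}
The first term is supported in $2^jS$ and the second in $2^jE$. At a fixed $\xi$ we have $U_jF(\xi)=F(\xi)$ for all large $j$. So for $f\in L^2(2S)$ there is a pointwise limit
\[
\Phi f=\lim_{J\to\infty}U_J\cdots U_2U_1f .
\]

Formula \eqref{E:step} describes a random walk. At time $j=1,2,\dots$, a particle at $\xi$ jumps to $\xi+2^jk$ with probability $\sin^2\theta(2^{-j}\xi)$, and otherwise stays. If the initial density is $|f|^2$, then $|U_J\cdots U_1f|^2$ is the density at time $J$. A particle which jumps infinitely often leaves every bounded set, so $|\Phi f|^2$ is the final density of the other particles.

\begin{lemma}\label{L:wavelet}
Suppose that, for almost every starting point in $2S$, the particle almost surely jumps only finitely often. Then $\Phi$ is an isometry, and $\hat\psi=\Phi U\one_E$ defines a wavelet, for $L^2(\R)$ if $\X=\R$ and for $H^2$ if $\X=(0,\infty)$. If $\X=\R$, $k=2^n$, and $0<\theta<\pi/2$ on a set of positive measure, then $\psi\in\cM_n$.
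\end{lemma}
\begin{proof}
The hypothesis gives $\|\Phi f\|_2=\|f\|_2$, so the limit defining $\Phi f$ holds in $L^2$. For $i\ge0$, $U_i$ commutes with multiplication by $e(\xi)$. Hence the Fourier transform of $D^jT^l\psi$ is $\lim_JU_J\cdots U_jF_{j,l}$, where
\[
F_{j,l}(\xi)=2^{-j/2}e(-2^{-j}l\xi)\one_{2^jE}(\xi).
\]
For fixed $j$ these functions are orthonormal. If $j<j'$, then $U_{j'-1}\cdots U_jF_{j,l}$ is supported in $2^{j'}S$, so it is orthogonal to $F_{j',l'}$. Applying $U_J\cdots U_{j'}$ to both, we see that the whole system is orthonormal.

The terms in \eqref{E:step} have disjoint supports, so $\Phi f=\rho\cdot(f\circ\sigma)$ for functions $\rho:\X\to\R$ and $\sigma:\X\to2S$ independent of $f$. Here $\rho=\Phi\one_{2S}$ lies in $L^2$ and equals $1$ near the origin. Rescaling gives $\rho(2\xi)=\Phi U\one_S(\xi)$. Since $(U\one_S)^2+(U\one_E)^2=1$ on $2S$, we obtain
\[
\hat\psi(\xi)^2=\rho(\xi)^2-\rho(2\xi)^2 .
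\]
Thus $\rho(2^j\xi)^2$ is nonincreasing in $j$. Its integral tends to $0$, so $\sum_{j\in\Z}\hat\psi(2^j\xi)^2=1$ almost everywhere on $\X$. An orthonormal affine system with generators $\psi^1,\dots,\psi^q$ is complete in $L^2(\R)$ if $\sum_i\sum_j|\widehat{\psi^i}(2^j\xi)|^2=1$ almost everywhere \cite{Bo,R}. We apply this to $\psi$ if $\X=\R$, and to the pair $\psi,\bar\psi$ otherwise.

Finally, let $\X=\R$ and $k=2^n$. The function $\hat\psi$ vanishes off $E+k\Z$, and $E$ tiles by integer translations, so $\psi\in\cL_n$ by Theorem~\ref{T:weber}. The isometry $\Phi$ commutes with multiplication by $2k$-periodic functions, so it preserves $\sum_l|f(\xi+2kl)|^2$ almost everywhere. Where $0<\theta(\xi)<\pi/2$, the function $U\one_E$ is nonzero at both $\xi$ and $\xi+k$. For almost every such $\xi$, then, $\hat\psi$ is nonzero at a point of $\xi+2k\Z$ and at a point of $\xi+k+2k\Z$. Hence $\psi\notin\cL_{n+1}$.
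\end{proof}

\section{A Characterization of the Weights}

We now assume \eqref{E:nqa} and choose $\theta$. The plan is to lead the particles which start near a discontinuity into a sequence of traps. In the $n$th trap the walk splits in two over and over, and it escapes with a small amplitude $\sin\eps_n$ on each round. All of the $L^2$ norm escapes eventually, but the splitting leaves an $L^1$ norm of order $\eps_n$. The traps are placed before the $\eps_n$ are chosen, so their complexity does no harm.

We may suppose that $\omega(x)\ge\log(1+|x|)$. Let $\cD$ be the class of compactly supported $F$ with $|F^\vee|\le C_\lambda e^{-\lambda\omega}$ for every $\lambda>0$. A family in $\cD$ is \emph{bounded} if the supports and the constants $C_\lambda$ are uniform. Because of \eqref{E:nqa}, for any compact subset of an open set there is an $F\in\cD$, with $0\le F\le1$, which equals $1$ on the former and is supported in the latter \cite[Sections 1.3--1.4]{Bj}.

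By subadditivity of $\omega$, bounded families remain bounded under products, under a fixed affine change of variable, and under composition with an entire function vanishing at $0$. Put $\|F\|_\lambda=\int|F^\vee|e^{\lambda\omega}$. The class of $F$ for which all these norms are finite is invariant under dilation.

\medskip
\noindent\emph{The intervals.}
Choose distinct points $z_1=k,z_2,\dots,z_q$ in $[k,2k)$ so that every positive endpoint of $E$ has the form $2^jz_i$. Take $0<r<\delta$ so small that the intervals $2^j[z_i-2r,z_i+2r]$, $j\in\Z$, are pairwise disjoint. Then take an integer $m$ with $2^{-m}4k<r$, and set
\begin{gather*}
Z_0=2^{-m}\{z_1,\dots,z_q\},\qquad Y=2^{-m}\bigcup_i[z_i-r,z_i+r],\\
Y'=2^{-m}\bigcup_i[z_i-2r,z_i+2r].
\end{gather*}
Thus $Y'\subset(0,r)$, and the sets $2^jY'$ are pairwise disjoint.

We use three letters $\la,\lb,\lc$, with $\ell(\la)=1$, $\ell(\lb)=2$, $\ell(\lc)=3$. For a letter $s$ let
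\[
g_s(x)=2^{-m}(k+2^{-\ell(s)}x).
\]
The three sets $g_s(Y')$ are disjoint, and they lie in $2^{-m}(k,k+r)\subset\inte Y\setminus Z_0$. For a word $u=s_t\cdots s_1$ put $g_u=g_{s_t}\circ\dots\circ g_{s_1}$, $Y_u=g_u(Y)$ and $Y'_u=g_u(Y')$. Then $Y'_{us}\subset\inte Y_u$, and $Y'_u\cap Y'_v=\emptyset$ unless one of the words $u,v$ begins with the other.

Fix $\chi\in\cD$ with $0\le\chi\le1$, equal to $1$ on $Y$ and supported in $\inte Y'$, and let $\chi_u=\chi\circ g_u^{-1}$. Choose compact neighborhoods $N_n\subset\inte Y$ of $Z_0$, $n\ge1$, which miss the sets $Y'_s$ and satisfy $N_{n+1}\subset\inte N_n$ and $\bigcap N_n=Z_0$. Let $\nu_n\in\cD$, $0\le\nu_n\le1$, equal $1$ on $N_{n+1}$ and be supported in $N_n$. For $n\ge1$ put
\[
B_n=Y_{\la\lb\lc^n}\cup Y_{\lb\la\lc^n}\cup N_n,\qquad
h_n=\chi_{\la\lb\lc^{n+1}}+\chi_{\lb\la\lc^{n+1}}+\nu_n .
\]
Then $h_n=1$ on $B_{n+1}$, and $\supp h_n\subset B_n\subset Y\setminus Y'_\lc$.

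Call a word \emph{closed of order $n$} if it begins with one of the four words
\[
\la\lb\lc^n\la,\quad\la\lb\lc^n\lb,\quad\lb\la\lc^n\la,\quad\lb\la\lc^n\lb .
\]
Let $C_n$ be the union of the sets $Y_u$, and $\eta_n$ the sum of the functions $\chi_u$, over these four words. The set $C_n$ is the $n$th trap. The $\eta_n$ have disjoint supports.

\medskip
\noindent\emph{The angle.}
Given a sequence $\eps$ with $1=\eps_0\ge\eps_1\ge\eps_2\ge\dots>0$, define
\[
\beta=\chi_\lc-\sum_{n\ge1}h_n\circ g_\lc^{-n},\qquad\eta=\sum_{n\ge1}\eps_n\eta_n,
\]
\[
\theta_\la=\tfrac\pi4\beta+\tfrac\pi2\chi_{\lb\lc},\qquad
\theta_\lb=\tfrac\pi2\beta+\tfrac\pi2\chi_{\la\lc},\qquad
\theta_\lc=\tfrac\pi2\chi-\eta .
\]
The functions $\beta,\chi_{\lb\lc},\chi_{\la\lc},\eta$ have disjoint supports in $Y$. In particular, $\theta_\lc=\pi/2$ wherever $\theta_\la$ or $\theta_\lb$ is nonzero. We take
\[
\theta(\xi)=\theta_\la(2\xi)+\theta_\lb(4\xi)+\theta_\lc(8\xi).
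\]

A particle starting at $x\in Y'$ can make its first jump only at one of the times $\ell(s)$. The amplitudes of these three events, and of never jumping, are
\[
t_\la=\sin\theta_\la,\quad t_\lb=\cos\theta_\la\sin\theta_\lb,\quad
t_\lc=\cos\theta_\la\cos\theta_\lb\sin\theta_\lc,\quad t_0=\cos\theta_\lc .
\]
On $Y$ we have $t_0=\sin\eta$. After a jump at time $\ell(s)$ the particle is at $2^{\tau(s)}g_s(x)$, where $\tau(s)=m+\ell(s)$, and it cannot move again until after time $\tau(s)$. So for $f$ supported in $Y'$,
\begin{equation}\label{E:renew}
\Phi f(\xi)=t_0(\xi)f(\xi)+\sum_s\Phi\big[(t_sf)\circ g_s^{-1}\big](2^{-\tau(s)}\xi).
\end{equation}

Extend $\tau$ additively to words. Then $g_u(x)=2^{-\tau(u)}(x+k_u)$, with integers $k_u$ satisfying $k_{vu}=k_u+2^{\tau(u)}k_v$. Define $A_\emptyset=1$ and $A_{su}=A_u\cdot(t_s\circ g_u)$. We iterate \eqref{E:renew}. The supports of the remainders move off to infinity, so
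\begin{equation}\label{E:paths}
\Phi f(\xi)=\sum_u\big(f\cdot A_u\cdot(t_0\circ g_u)\big)(\xi-k_u).
\end{equation}

A word records the successive jumps from right to left; we call its final segments its \emph{stages}. In the rescaled position $x\in Y$, the walk obeys three rules.
\begin{enumerate}
\item[(R1)] On $Y_{\la\lc}$ we have $t_\lb=1$, and on $Y_{\lb\lc}$ we have $t_\la=1$.
\item[(R2)] On $N_1$, and on $Y_{ss'}$ for $s,s'\in\{\la,\lb\}$, we have $t_\la=t_\lb=0$.
\item[(R3)] Let $x\in Y\setminus Y_\lc$ and $j\ge1$. At the point $g_\lc^j(x)$ we have $t_\lc=1$ if $h_j(x)=1$, and $t_\la=t_\lb=2^{-1/2}$ if $h_j(x)=0$.
\end{enumerate}
The first two are immediate from the definitions. The third holds because $\beta(g_\lc^j(x))=1-h_j(x)$, since every $h_i$ is supported in $Y\setminus Y_\lc$.

\medskip
\noindent\emph{The singular set.}
Put $K_0=Y$ and, for $N\ge1$,
\[
K_N=Y_{\lc^N}\cup Y_{\la\lc^N}\cup Y_{\lb\lc^N}\cup\bigcup_{j=0}^{N-1}g_\lc^j(B_N).
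\]
These sets are compact, and $K_{N+1}\subset\inte K_N$. If $x_*$ is the fixed point of $g_\lc$, their intersection is the countable set
\[
Z=\{x_*,g_\la x_*,g_\lb x_*\}\cup\bigcup_{j\ge0}g_\lc^j\big(Z_0\cup\{g_{\la\lb}x_*,g_{\lb\la}x_*\}\big).
\]
This description shows that each $g_s$ maps $Y'\setminus Z$ into $Y\setminus Z$. The series defining $\beta$ is locally finite away from $x_*$, and the series defining $\eta$ is locally finite away from $g_{\la\lb}x_*$ and $g_{\lb\la}x_*$.

\begin{lemma}\label{L:walk}
The walk has the following properties.
\begin{enumerate}
\item[i)] If $x\in K_N$ and $t_s(x)\ne0$, then $g_s(x)\in K_N$. Moreover, $\eta_n=0$ on $K_N$ for $n<N$.
\item[ii)] A particle in $C_n$ stops with amplitude $\sin\eps_n$. Otherwise it follows one of the words $\la\lb\lc^n$, $\lb\la\lc^n$, each with amplitude $2^{-1/2}\cos\eps_n$, and returns to $C_n$.
\item[iii)] Let $\Gamma\subset Y\setminus Z$ be compact. The words $u$ which have no closed stage, and for which $A_u$ does not vanish identically on $\Gamma$, have length bounded independently of $\eps$.
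\end{enumerate}
\end{lemma}
\begin{proof}
i) Let $N\ge1$. Every $g_s$ maps $Y_{\lc^N}$ into $K_N$. By (R1), a particle in $Y_{\la\lc^N}\cup Y_{\lb\lc^N}$ moves into $B_N$. On $g_\lc^j(B_N)$, $0\le j<N$, only the letter $\lc$ is possible, by (R2) and (R3). It leads into $g_\lc^{j+1}(B_N)\subset K_N$. Finally, $\eta_n$ is supported in $Y_{\la\lb}\cup Y_{\lb\la}$. The part of $K_N$ in this set is $Y_{\la\lb\lc^N}\cup Y_{\lb\la\lc^N}$, which misses $\supp\eta_n$ if $n<N$.

ii) At $x\in C_n$ we have $t_0=\sin\eps_n$ and $t_\lc=\cos\eps_n$. Also $h_j(x)=1$ for $1\le j<n$, and $h_n(x)=0$. By (R3), the letter $\lc$ is used exactly $n$ times and is followed by $\la$ or $\lb$, each with amplitude $2^{-1/2}$. By (R1), the other of these two letters comes next. Since $x\in Y_\la\cup Y_\lb$, the new position is in $C_n$.

iii) We first bound a run of the letter $\lc$ which starts in a compact set $\Gamma'\subset Y\setminus Z$. Choose $N$ with $\Gamma'\cap K_N=\emptyset$. A point of $\Gamma'$ has the form $g_\lc^j(x)$ with $j<N$ and $x\in Y\setminus(Y_\lc\cup B_N)$. Then $h_N(x)=0$, so by (R3) the run has length at most $N$.

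By (R2), one of the first three letters used is $\lc$. From then on, by (R1) and (R2), the letters come in runs of $\lc$, separated by single pairs $\la\lb$ or $\lb\la$. When the second such pair is complete, the word is closed. The images of $\Gamma$ under words of bounded length form a compact subset of $Y\setminus Z$. So the first run has bounded length, and then so does the second.
\end{proof}

\begin{lemma}\label{L:estimate}
Let $N\ge0$ and let $\Gamma\subset K_N\setminus Z$ be compact. Let $f$, which may depend on $\eps$, be supported in $\Gamma$ and range over a bounded family in $\cD$. Then for each $\lambda>0$ there is a constant $M$, independent of $\eps$, such that $\|\Phi f\|_\lambda\le M\eps_N$.
\end{lemma}
\begin{proof}
For a fixed word $u$, the sets $g_v(\Gamma)$, with $v$ a stage of $u$, are compact and miss $Z$. Only finitely many terms of $\beta$ and $\eta$ meet them, so the functions $fA_u$ form a bounded family in $\cD$. By Lemma~\ref{L:walk}~i), $g_u(x)\in K_N$ wherever $fA_u(x)\neq0$.

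By Lemma~\ref{L:walk}~iii), finitely many words without a closed stage contribute to \eqref{E:paths}. For each of them,
\[
fA_u\cdot(t_0\circ g_u)=\sum_nfA_u\sin(\eps_n\eta_n\circ g_u),
\]
where $n\ge N$ runs over a finite set independent of $\eps$. The functions $\eps_n^{-1}\sin(\eps_n\eta_n\circ g_u)$ are bounded in $\cD$, so these terms obey the estimate.

We group the remaining words by their first closed stage $u$. Again there are finitely many such $u$, and each has order $n\ge N$. The words $v'=\la\lb\lc^n$ and $v''=\lb\la\lc^n$ take the same time $p=\tau(v')=\tau(v'')\ge2$, while $k_{v'}\ne k_{v''}$. Put
\[
Q(x)=2^{-1/2}\big(e(k_{v'}x)+e(k_{v''}x)\big).
\]
By Lemma~\ref{L:walk}~ii), the group belonging to $u$ has inverse Fourier transform
\begin{equation}\label{E:group}
\sin\eps_n\,(fA_u)^\vee(x)\,e(k_ux)\sum_{t\ge0}(\cos\eps_n)^t\prod_{i=0}^{t-1}Q(2^{\tau(u)+ip}x).
\end{equation}

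Now $|Q(x)|=(1+\cos y)^{1/2}$, where $y=2\pi(k_{v'}-k_{v''})x$, and
\[
(1+\cos y)^{1/2}\le1+\tfrac12\cos y-\tfrac1{12}\cos^2y=\tfrac{23}{24}+\tfrac12\cos y-\tfrac1{24}\cos2y .
\]
Indeed, with $z=(1+\cos y)^{1/2}\le\sqrt2$, the difference of the two sides is $\frac1{12}(z-1)^2(6-(z+1)^2)\ge0$. Since $2^p\ge4$, a sum $\sum_id_i2^{ip}$ with integers $|d_i|\le2$ vanishes only if every $d_i$ does. Therefore
\[
\int_0^1\prod_{i=0}^{t-1}|Q(2^{\tau(u)+ip}x)|\,dx\le\Big(\frac{23}{24}\Big)^t .
\]
The product has period $1$. So the series \eqref{E:group} converges in $L^1_{\lambda\omega}$, with norm at most
\[
24\,\eps_N\sum_{l\in\Z}\ \sup_{[l,l+1]}|(fA_u)^\vee|e^{\lambda\omega}.
\]
The last sum is bounded independently of $\eps$.
\end{proof}

\begin{theorem}\label{T:exist}
Assume \eqref{E:nqa}. The sequence $\eps$ can be chosen so that $\hat\psi=\Phi U\one_E$ defines a wavelet in $L^1_\omega$. If $\X=\R$ and $k=2^n$, then $\psi$ is real, even, and in $\cM_n$. As $r\to0$, $\hat\psi\to\one_E$ in $L^2$.
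\end{theorem}
\begin{proof}
Apart from countably many starting points, the first jump takes a particle to a rescaled position in $Y\setminus Z$. By Lemma~\ref{L:walk}~iii), it then stops or enters a trap after finitely many jumps. In $C_n$ it stops with probability $\sin^2\eps_n>0$ on each round. So Lemma~\ref{L:wavelet} applies for every $\eps$. Note that $0<\theta_\lc<\pi/2$ where $0<\chi<1$. If $\X=\R$, then $\hat\psi$ is real and even, and hence so is $\psi$.

We next claim that, on $(0,\infty)$,
\begin{equation}\label{E:decomp}
\hat\psi(\xi)=F_0(\xi)+\sin\eta(2^{-m}\xi)-\sin\theta_\lc(8\xi)+\sum_{i=1}^I(\Phi f_i)(2^{-j_i}\xi).
\end{equation}
Here $F_0\in\cD$, $I$ and the $j_i$ do not depend on $\eps$. Each $f_i$ is supported in $Y$ and is \emph{regular off $Z$}, meaning that $\kappa f_i$ is bounded in $\cD$, as $\eps$ varies, for each $\kappa\in\cD$ vanishing near $Z$. To see this, apply $\Phi$ to the three terms of
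\[
U\one_E=\one_E+\big(\cos\theta(\cdot-k)-1\big)-\sin\theta .
\]

The set $E$ meets finitely many of the sets $2^jY'$, all with $j\ge1$, and $\Phi$ fixes the part of $\one_E$ outside them. On $2^jY'$ we use \eqref{E:renew}, rescaled. The particles which never jump contribute
\[
\one_E\prod_j\cos\theta_\lc(2^{-j}\cdot)=F_0+\sin\eta(2^{-m}\cdot),\qquad
F_0=\one_E\prod_j\cos\big(\tfrac\pi2\chi(2^{-j}\cdot)\big),
\]
because $2^m\supp\eta\subset E$ and $E$ tiles by dilation. The function $F_0$ vanishes near the endpoints of $E$, so it lies in $\cD$. The other particles contribute dilates of $\Phi f$, with $f=(t_s\one_{2^{-j}E})\circ g_s^{-1}$.

The second term equals $\sum_s(\cos\theta_s-1)(g_s^{-1}(2^{-m}\xi))$. It contributes dilates of $\Phi f$, with $f=(\cos\theta_s-1)\circ g_s^{-1}$.

In the third term, $\sin\theta_\lc(8\xi)$ is fixed by $\Phi$. The parts $\sin\theta_\lb(4\xi)$ and $\sin\theta_\la(2\xi)$ are certain to jump, since $\theta_\lc=\pi/2$ on their supports. They contribute dilates of $\Phi f$, where $-f$ is one of
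\[
\sin\theta_\lb\circ g_\lc^{-1},\qquad(\sin\theta_\la\sin\theta_\lb)\circ g_\lb^{-1},\qquad(\sin\theta_\la\cos\theta_\lb)\circ g_\lc^{-1}.
\]

It remains to locate the singularities of these functions $f$. The angles $\theta_\la,\theta_\lb$ are singular only at $x_*$, and every $g_sx_*$ is in $Z$. The angle $\theta_\lc$ is singular only at $g_{\la\lb}x_*$ and $g_{\lb\la}x_*$. It enters only when we compose with $g_\lc^{-1}$, and $g_\lc$ sends both points into $Z$. The function $\one_{2^{-j}E}$ is locally constant on $Y'\setminus Z_0$; near $Z_0$ we have $t_\la=t_\lb=0$, and $g_\lc(Z_0)\subset Z$. This proves the claim.

Let $\kappa_0=\chi$. For $N\ge1$, take $\kappa_N\in\cD$ equal to $1$ on $K_{N+1}$ and supported in $K_N$. Off the countable set $Z$,
\[
f_i=\sum_{N\ge0}f_i\cdot(\kappa_N-\kappa_{N+1}),
\]
and the $N$th term is supported in $K_N\setminus\inte K_{N+2}$. By Lemma~\ref{L:estimate}, there are constants $M_{N,\lambda}$, independent of $\eps$, such that
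\[
\sum_{i=1}^I\big\|\Phi[f_i\cdot(\kappa_N-\kappa_{N+1})]\big\|_\lambda\le M_{N,\lambda}\,\eps_N .
\]
After enlarging them, we also have, for $N\ge1$,
\[
\|\sin(\eps_N\eta_N)\|_\lambda+\|\cos(\eps_N\eta_N)-1\|_\lambda\le M_{N,\lambda}\,\eps_N .
\]
Now choose $\eps$ so that $M_{N,N}\,\eps_N\le2^{-N}$ for all $N\ge1$. The norms increase with $\lambda$, so each $\|\Phi f_i\|_\lambda$ is finite for every $\lambda$. The same is true of
\[
\sin\eta=\sum_N\sin(\eps_N\eta_N),\qquad
\sin\theta_\lc=\sin(\tfrac\pi2\chi)+\sum_N\big(\cos(\eps_N\eta_N)-1\big).
\]
By \eqref{E:decomp}, $\psi\in L^1_\omega$.

For the last assertion, the isometry $\Phi$ gives
\[
\|\hat\psi-\one_E\|_2\le\|U\one_E-\one_E\|_2+\|\Phi\one_E-\one_E\|_2 .
\]
Both terms are $O(\sqrt r)$, since $\supp\theta\subset(0,r)$ and $\Phi$ fixes $\one_E$ apart from a piece of measure $O(r)$.
\end{proof}

Together with Section 2, this determines the weights completely.

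\begin{theorem}\label{T:main}
For a weight $\omega$, the following statements are equivalent.
\begin{enumerate}
\item[i)] $\int\omega(x)(1+x^2)^{-1}dx<\infty$.
\item[ii)] For every $n\ge1$, $L^1_\omega$ contains a wavelet of class $\cM_n$.
\item[iii)] $L^1_\omega$ contains a wavelet which is not an MRA wavelet.
\item[iv)] $L^1_\omega$ contains a wavelet for $H^2$.
\end{enumerate}
\end{theorem}
\begin{proof}
Theorem~\ref{T:exist}, applied to the sets \eqref{E:journe} and to $E=[1,2]$, shows that i) implies ii) and iv). By Lemma~\ref{L:nonMRA}, ii) implies iii). By Theorem~\ref{T:qa}, each of iii) and iv) implies i).
\end{proof}

\section{Examples}

\begin{example}\label{X:journe}
For $n=1$, the set \eqref{E:journe} is Journ\'e's set $\pm([\frac27,\frac12]\cup[2,\frac{16}7])$. Take $\omega(x)=|x|^{1/2}$. Then Journ\'e's wavelet is an $L^2$ limit of real, even, non-MRA wavelets with $\int|\psi|e^{\sqrt{|x|}}<\infty$. Their Fourier transforms are infinitely differentiable on $\R$, and every derivative vanishes at infinity. The set $E=[1,2]$ gives wavelets for $H^2$ with the same decay. So the hypothesis $\hat\psi(\xi)=O(|\xi|^{-1/2-\epsilon})$ cannot be dropped from either of the results quoted in the introduction, even when $\hat\psi$ is smooth.
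\end{example}

\begin{example}
For $\gamma>0$ let $\omega(x)=|x|/\log^\gamma(e^\gamma+|x|)$. This is a weight, since $\omega$ increases and $\omega(x)/x$ decreases on $(0,\infty)$. By Theorem~\ref{T:main}, $L^1_\omega$ contains a non-MRA wavelet exactly when $\gamma>1$.
\end{example}

\begin{example}
Let $1\le p<\infty$, and consider the condition
\[
\int(1+|x|)^N|\psi(x)|^p\,dx<\infty\quad\text{for all }N.
\]
If $p\ge2$, it forces an MRA, by H\"older's inequality and Theorem~\ref{T:moment}. If $p<2$, it does not. Indeed, the wavelets of Example~\ref{X:journe} satisfy it, because the integral is at most
\[
\Big(\int(1+|x|)^{N/(2-p)}|\psi|\Big)^{2-p}\Big(\int|\psi|^2\Big)^{p-1}.
\]
Theorem~\ref{T:moment} also shows that those wavelets are necessarily unbounded.
\end{example}

\begin{example}
Journ\'e's wavelet is $O(1/|x|)$, so $\int|x|^{1-\epsilon}|\psi|^2<\infty$ for $0<\epsilon\le1$. Thus the exponent in Theorem~\ref{T:moment} is sharp. For the same reason, the pointwise bound $|\psi(x)|\le C(1+|x|)^{-\gamma}$ forces an MRA if and only if $\gamma>1$.
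\end{example}

\end{document}
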